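\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thmbig}{Theorem}
\renewcommand{\thethmbig}{\Alph{thmbig}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\B{\mathcal{B}}
\def\Sw{\mathcal{S}}
\def\Nb{\mathcal{N}}
\def\id{\mathrm{id}}
\def\eps{\varepsilon}
\def\hL{\hat\Lambda}
\def\hp{\hat\pi}
\def\inn{\mathrm{in}}
\def\out{\mathrm{out}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\textbf{\textsc{Structurally stable wandering domains in the Eremenko--Lyubich class}}}
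\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A guiding principle of one-dimensional holomorphic dynamics is that a map which is stable in its full parameter space should be hyperbolic. We show that this principle fails for entire functions with a bounded set of singular values. We construct such a function $f$ which has a wandering domain, has no attracting cycles, and is quasiconformally conjugate on the whole plane to every nearby map in its quasiconformal equivalence class $M_f$. Thus wandering domains can occupy an open subset of the full parameter space of an Eremenko--Lyubich function. The same method gives a structurally stable function with bounded singular set and infinitely many attracting cycles. The proof rests on a renormalisation scheme in which each level cancels, to first order, the effect of a perturbation on the previous one.
\end{abstract}

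\section{Introduction}\label{sec:intro}
Let $f$ be a transcendental entire function. Its \textit{Fatou set} is the largest open set on which the iterates $f^n$ form a normal family, and its \textit{Julia set} $J(f)$ is the complement; see \cite{Ber93} for background. A component of the Fatou set which is not eventually periodic is a \textit{wandering domain}. We write $S(f)$ for the closure of the set of critical and finite asymptotic values. The function is of \textit{finite type} if $S(f)$ is finite, and belongs to the \textit{Eremenko--Lyubich class} $\B$ if $S(f)$ is bounded. It is \textit{hyperbolic} if $f\in\B$ and every point of $S(f)$ lies in the basin of an attracting cycle. A hyperbolic function has finitely many attracting cycles and no wandering domains.

The parameter space of $f$ is its \textit{quasiconformal equivalence class} $M_f$, which consists of the entire functions $\psi\circ f\circ\varphi^{-1}$ with $\psi,\varphi\colon\C\to\C$ quasiconformal. A family of such functions in which $\psi$ and $\varphi$ depend holomorphically on the parameter is called \textit{natural}. For $f$ of finite type, Eremenko and Lyubich \cite{EL92} showed that $M_f$ is a finite-dimensional manifold in which stable maps are dense, as Ma\~n\'e, Sad, and Sullivan \cite{MSS83} and Lyubich \cite{Lyu83} had done for rational maps. For more general $f$, Ferreira and van Strien \cite{FvS} parametrised $M_f$ by a Banach manifold $T_f$, built from the Teichm\"uller space of $S(f)$. In the same paper they attached a multiplier-like invariant to a wandering domain, and studied its variation in families over which the Julia set moves holomorphically. This leads to two questions.
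\begin{enumerate}[(1)]
\item If $f\in\B$ is stable in $M_f$, must it be hyperbolic?
\item Can a wandering domain of $f\in\B$ survive \emph{every} small perturbation in $M_f$?
\end{enumerate}
The first is the counterpart in $\B$ of the central conjecture of rational dynamics: there, by \cite{MSS83}, a positive answer is equivalent to density of hyperbolicity. We answer both questions.

\subsection{Stability without hyperbolicity}
\begin{definition}\label{def:stable}
A quasiconformal map $\psi\colon\C\to\C$ with Beltrami coefficient $\mu_\psi$ is \textit{$\eps$-small} if $\|\mu_\psi\|_\infty$, $|\psi(0)|$ and $|\psi(1)-1|$ are at most $\eps$. An entire function $f$ is \textit{structurally stable in $M_f$} if there exists $\eps>0$ with the following property: every entire function $\psi\circ f\circ\varphi^{-1}$ with $\psi$ and $\varphi$ both $\eps$-small is quasiconformally conjugate to $f$ on $\C$.
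\end{definition}

These perturbations account for a full neighbourhood of the base point of $T_f$. In particular, no relation between the singular values is imposed. Closeness is meant in this quasiconformal sense throughout, and not in the sense of locally uniform convergence.

\begin{thmbig}[A stable wandering domain]\label{thm:A}
There exists $f\in\B$ which is structurally stable in $M_f$ and has a wandering domain. Every singular orbit of $f$ is unbounded, so $f$ has no attracting or parabolic cycles.
\end{thmbig}

\begin{thmbig}[Infinitely many stable attractors]\label{thm:B}
There exists $f\in\B$ which is structurally stable in $M_f$ and has infinitely many attracting cycles.
\end{thmbig}

Neither function is hyperbolic, so the answer to (1) is negative and the answer to (2) is positive. The proof also gives the following.

\begin{cor}\label{cor:fam}
Let $f$ be the function constructed for Theorem \ref{thm:A} or Theorem \ref{thm:B}, and let $(f_\lambda)$ be any natural family over a Banach analytic manifold with $f_{\lambda_0}=f$. Over some neighbourhood of $\lambda_0$, the Julia set moves holomorphically and every $f_\lambda$ is quasiconformally conjugate to $f$.
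\end{cor}

For example, in the case of Theorem \ref{thm:A}, the function $af+b$ has a wandering domain for all $(a,b)\in\C^2$ close to $(1,0)$. Moreover, the stability hypothesis under which the distortion map of \cite{FvS} is defined holds in every natural family through $f$.

Let us compare these statements with earlier work. Hyperbolic functions are $J$-stable in natural families \cite[Proposition 3.2]{RS17}, and Rempe and van Strien \cite{RvS15} proved density of hyperbolicity in certain real families of finite type. Astorg, Benini, and Fagella \cite{ABF24} showed that $J$-stability is equivalent to passivity of all singular values, with no finiteness assumption. It is known that \emph{density of stability} can fail when $S(f)$ is infinite \cite{ABF21,ABF24}, and Epstein and Rempe found a Newhouse phenomenon, with infinitely many attractors, in class $\B$ (unpublished; see the introduction of \cite{ABF21}). Those results concern robust bifurcations. Ours show that the other half of the classical picture also fails, inside the stability locus.

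Wandering domains do not exist for functions of finite type \cite{EL92,GK86}. By a recent theorem of Ye \cite{Ye26}, they also do not exist for $f\in\B$ when the accumulation points of $S(f)$ lie in the Fatou set. So the function of Theorem \ref{thm:A} has a singular value in its Julia set which no perturbation makes active. The first wandering domains in $\B$ were constructed by Bishop \cite{Bis15}; see also \cite{FJL19,MS20}. In these constructions infinitely many singular values are tuned so that their orbits hit smaller and smaller targets. A given wandering domain can be deformed within a family designed for the purpose \cite{FH09,FvS}. As far as we know, however, no non-hyperbolic function in $\B$ was previously known to be stable in the whole of $M_f$. Our functions have infinitely many singular values, and we make no claim about question (1) for finite type.

\subsection{A construction that corrects its own errors}
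The singular values of $f$ will accumulate at a point $v$ through a geometric sequence of scales. An iterate $f^{k_j}$ carries the $j$-th scale at $v$ to a neighbourhood of the point $e^j$. In suitable charts, the inverse of this iterate is a map $E_j$ close to the identity. After a perturbation, one expects the error in $E_j$ to be multiplied by a large factor at each change of scale, and the structure to break down.

To prevent this, we place near $e^j$ three discs on which $f$ is almost a M\"obius map back to the $j$-th scale. Up to changes of chart, $E_{j+1}$ is then the product of the four conjugates of $E_j$ by a Klein four-group. This group fixes no non-zero element of $\mathfrak{sl}_2(\C)$, so a M\"obius error of size $t$ in $E_j$ leaves an error of size only $O(t^2)$ in $E_{j+1}$. Cancelling errors by recursive averaging over a finite group is an idea known in quantum control as dynamical decoupling \cite{VKL99,KL05}.

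Two difficulties remain. The part of the error which is not M\"obius is controlled by Nehari's inequality, but only if we know that no singular orbit runs ahead of the construction. Furthermore, the correcting discs create singular values of their own, along curves which must cross the Julia set. We open gaps of size $\gamma$ in these curves, at the cost of errors of size $\gamma^2$.

The paper is organised as follows. Section \ref{sec:prelim} collects standard tools. Section \ref{sec:approx} proves an approximation theorem with control of all singular values, which is used in Section \ref{sec:constr} to construct $f$. Section \ref{sec:pert} contains the main induction, and Section \ref{sec:proofs} deduces the results above. Two computations are deferred to Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}
We write $\D(a,r)$ for an open disc, $\D=\D(0,1)$, and $\Nb(X,r)$ for the open $r$-neighbourhood of a set $X$. Composition is often written as juxtaposition.

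\subsection{Singular values}
A point lies outside $S(f)$ if and only if it has a disc neighbourhood $D$ such that every component of $f^{-1}(D)$ is mapped conformally onto $D$. We have $S(\psi f\varphi^{-1})=\psi(S(f))$. If $f\in\B$, then $S(f^k)\subset\bigcup_{0\le n<k}f^n(S(f))$. If moreover $S(f)\subset\overline\D(0,\rho)$, then $f$ maps each component of $f^{-1}(\{|z|>\rho\})$ onto $\{|z|>\rho\}$ as a universal covering \cite[\S2]{EL92}.

The following consequence of Rouch\'e's theorem will often be used without comment.

\begin{lemma}\label{lem:rouche}
Let $u$ be holomorphic on $\D(c,\rho)$ with $|u-\id|\le\rho/10$. Then each $w\in\D(c,\rho/2)$ has exactly one preimage under $u$. It depends holomorphically on $w$ and lies within $\sup|u-\id|$ of $w$.
\end{lemma}

\begin{lemma}\label{lem:limit}
If entire functions $f_n$ converge locally uniformly to a non-constant function $f$, then $S(f)\subset\overline{\bigcup_nS(f_n)}$.
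\end{lemma}
\begin{proof}
Let $D$ be a disc which meets no $S(f_n)$. In a given component of $f^{-1}(D)$, choose $z_0$ with $f'(z_0)\ne0$. The branches of $f_n^{-1}$ on $D$ taking $f_n(z_0)$ to $z_0$ form a normal family by Koebe's theorem. Any limit is a branch of $f^{-1}$ mapping $D$ onto that component.
\end{proof}

\subsection{Univalent functions}
The Schwarzian derivative $\Sw h=(h''/h')'-\frac12(h''/h')^2$ determines $h$ up to post-composition with a M\"obius map, and satisfies $\Sw(h_1\circ h_2)=((\Sw h_1)\circ h_2)\,(h_2')^2+\Sw h_2$. If $h$ is univalent on the half-plane $\Pi=\{\re\zeta>-1/2\}$, the Kraus--Nehari inequality states that
\begin{equation}\label{eq:nehari}
|\Sw h(\zeta)|\le\frac{3}{2(\re\zeta+1/2)^2}.
\end{equation}
If $h$ is univalent on $\D$, the growth theorem states that $|h(w)-h(0)|\le|h'(0)||w|/(1-|w|)^2$. See \cite{Leh87} for both.

\subsection{Holomorphic motions and conjugacies}
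By the $\lambda$-lemma \cite{MSS83}, a holomorphic motion of a set extends to its closure, and a holomorphic motion of $\C$ consists of quasiconformal maps. We also need the theorem of Bers and Royden \cite{BR86}: a holomorphic motion over $\D$ of a closed set $X\subset\C$ with at least two points has a unique extension to a holomorphic motion of $\C$ over $\D(0,1/3)$ whose Beltrami coefficients are \textit{harmonic} on $\C\setminus X$. This means that they have the form $\bar q/\sigma^2$, where $q$ is a holomorphic quadratic differential and $\sigma$ is the hyperbolic metric.

The next statement is the argument of McMullen and Sullivan \cite[\S7]{MS98}, adapted to our setting. Recall that the members of a natural family depend holomorphically on the parameter \cite[\S3]{FvS}.

\begin{prop}\label{prop:conj}
Let $f\in\B$, and let $g_\lambda=\psi_\lambda f\varphi_\lambda^{-1}$ be a natural family over the unit ball of a complex Banach space, with $\psi_0=\varphi_0=\id$. Suppose that for each $\lambda$ the points $g_\lambda^n(\psi_\lambda(s))$, where $n\ge0$ and $s\in S(f)$, are pairwise distinct. Then, for $\|\lambda\|<1/3$, the Julia set moves holomorphically and $g_\lambda$ is quasiconformally conjugate to $f$ on $\C$.
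\end{prop}
\begin{proof}
Let $h$ be a holomorphic motion of a set $X\supset S(f)$ which agrees with $\psi_\lambda$ on $S(f)$. We define its \textit{lift} $\tilde h$ on $f^{-1}(X)$. If $f(z)\in S(f)$, put $\tilde h_\lambda(z)=\varphi_\lambda(z)$. Otherwise, let $\tilde h_\lambda(z)$ be the continuous solution of
\[ g_\lambda(\tilde h_\lambda(z))=h_\lambda(f(z)),\qquad \tilde h_0(z)=z. \]
It exists, is unique, and is holomorphic in $\lambda$, because $(\lambda,z)\mapsto(\lambda,g_\lambda(z))$ is a covering over $\{(\lambda,w):w\notin\psi_\lambda(S(f))\}$. By uniqueness of lifts, $\tilde h$ is a holomorphic motion.

By hypothesis, $h_\lambda(f^n(s))=g_\lambda^n(\psi_\lambda(s))$ is a holomorphic motion of $X_0=\bigcup_{n\ge0}f^n(S(f))$, and its lift extends it. Lifting repeatedly and applying the $\lambda$-lemma, we obtain a motion $h$ of $X=\overline{\bigcup_nf^{-n}(X_0)}$ which is its own lift. The set $X$ is closed, infinite and completely invariant, so it contains $J(f)$.

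Restrict to a complex line through $0$, and let $\hat h$ be the Bers--Royden extension. Since $f\colon\C\setminus X\to\C\setminus X$ is a covering, the lift of $\hat h$ is another extension of $h$ with harmonic Beltrami coefficients. It therefore equals $\hat h$, that is, $g_\lambda\hat h_\lambda=\hat h_\lambda f$.
\end{proof}

\section{Entire functions with prescribed pieces}\label{sec:approx}
\begin{definition}
A \textit{block} is a triple $(V,A,\Sigma)$, where $V$ is a bounded Jordan domain, $A\colon V\to\C$ is holomorphic and non-constant, and $\Sigma\subset\C$ is compact, such that:
\begin{enumerate}[(i)]
\item for some distinct $q_1,q_2\in\partial V$, the map $A$ extends continuously to $\overline V\setminus\{q_1,q_2\}$ and sends $\partial V\setminus\{q_1,q_2\}$ into $\Sigma$;
\item for each disc $D\subset\C\setminus\Sigma$, every component of $A^{-1}(D)$ is mapped conformally onto $D$.
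\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:approx}
Let $(V_n,A_n,\Sigma_n)$, $n\ge1$, be blocks. Assume that the sets $\overline{V_n}$ are pairwise disjoint and tend to infinity, and that $\Sigma_n\cap\D(0,1/4)=\emptyset$. Given compact sets $K_n\subset V_n$ and numbers $\eps_n>0$, there is an entire function $f$ such that $|f-A_n|<\eps_n$ on $K_n$ for all $n$, and
\[ S(f)\subset\overline\D(0,1/8)\cup\overline{\textstyle\bigcup_n\Nb(\Sigma_n,\eps_n)}. \]
\end{theorem}

Related approximation theorems are due to Bishop and Lazebnik \cite{BL23} and to Rempe \cite{Rem14}. As in the latter, we correct an approximate solution by a Cauchy integral. The blocks are inserted one at a time. By a \textit{tube} we mean the image of the strip $\{|\re z|<1\}$ under a homeomorphism of $\C$.

\begin{lemma}\label{lem:insert}
Let $T$ be a tube, and let $a$ be entire with $|a|\le1/16$ on $\overline T$. Let $\Sigma$ be a compact set disjoint from $\D(0,1/4)$. Let $b$ be continuous on $\overline T$ and holomorphic on $T$, with $b(\partial T)\subset\Sigma$, and suppose that $b$ has property (ii) above. Then for each compact $K\subset T$ and each $\delta\in(0,1/32)$ there is an entire function $f$ with $|f-a|<\delta$ off $T$, $|f-b|<\delta$ on $K$, and
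\[ S(f)\subset\Nb(\Sigma',2\delta),\qquad\text{where }\Sigma'=S(a)\cup\overline\D(0,1/16)\cup\Sigma. \]
(If $a$ is constant, we put $S(a)=\emptyset$.)
\end{lemma}
\begin{proof}
Along the two sides of $T$, choose collars: tubes inside $T$, each sharing one side with $T$, whose closures are disjoint from each other and from $K$. Take them so thin that $b$ maps their closures into $\Nb(\Sigma,\delta/10)$. Then $1/10\le|b-a|\le L$ on the collars, with $L$ depending only on $\Sigma$. Fix $\beta>0$, small in terms of $\delta$ and $L$. In a simply connected domain, the hyperbolic disc of radius $\log5$ about $z$ has Euclidean diameter at most a constant times the distance from $z$ to the boundary. So, after making the collars thinner, we may assume that $a$ and $b$ oscillate by at most $\beta$ on each such hyperbolic disc of a collar.

\textit{Interpolation.} The function $\theta(t)=\pi^{-1/2}\int_{-\infty}^te^{-s^2}ds$ has $S(\theta)=\{0,1\}$. For large $R$, consider the slits $(-\infty,-R]$ and $[R,\infty)$. Let $\chi_-$ and $\chi_+$ be smooth functions with values in $[0,1]$ and gradient at most $2$, equal to $1$ within distance $1$ of the respective slit and to $0$ beyond distance $2$. Put
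\[ \tilde\theta=\theta-\chi_-\theta-\chi_+(\theta-1). \]
On the supports of $\chi_\pm$, both $\theta(t)$ and $\tilde\theta(t)$ lie within $e^{-|t|}$ of $\{0,1\}$, and we take $R$ so large that $e^{-|t|}<\delta/(5L)$ there. Let $\tau$ map each collar conformally onto the complement of the two slits, with the side on $\partial T$ corresponding to the left slit and the other side to the right slit. Define a smooth function on $\C$ by
\[ F=\begin{cases}a&\text{off }T,\\ a+(b-a)\cdot(\tilde\theta\circ\tau)&\text{on the collars},\\ b&\text{on the rest of }T.\end{cases} \]
With $u=\tau^{-1}$, the contribution of one collar to $\iint|\bar\partial F(w)|\,|w-z|^{-1}dA(w)$ is at most
\[ L\iint|\bar\partial\tilde\theta(t)|\frac{|u'(t)|}{|u(t)-z|}\,dA(t). \]
If $t_0$ is in the support of $\bar\partial\tilde\theta$, then $u$ is univalent on $\D(t_0,1)$. By Koebe's theorem, the integral of $|u'|/|u-z|$ over $\D(t_0,1/4)$ is then bounded by an absolute constant, whatever $z$ is. Hence the contribution is $O(Le^{-R})$, uniformly in $z$. It follows that
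\[ f(z)=F(z)+\frac1\pi\iint\frac{\bar\partial F(w)}{w-z}\,dA(w) \]
is entire, and that $|f-F|\le\delta/100$ on $\C$ if $R$ is large.

\textit{Singular values.} Suppose that $\dist(f(z_0),\Sigma')\ge\delta$, and let $c=F(z_0)$. We claim that there are $\rho\ge0.44\,\delta$ and a holomorphic map $h\colon\D(c,\rho)\to\C$ with $h(c)=z_0$ and $|Fh-\id|\le\rho/20$.

If $z_0$ is not in a collar, take $\rho=\delta/2$ and let $h$ be the appropriate branch of $a^{-1}$ or $b^{-1}$. Its image cannot meet a closed collar, since $a$ and $b$ take values within $\delta/10$ of $\Sigma'$ there. Thus $Fh=\id$.

If $z_0$ is in a collar, put $a_0=a(z_0)$, $b_0=b(z_0)$ and $2\rho=\min(|c-a_0|,|c-b_0|)\ge0.89\,\delta$. For $t\in\D(c,3\rho/2)$, the point $(t-a_0)/(b_0-a_0)$ has distance at least $\delta/(5L)$ from $\{0,1\}$. We can therefore define
\[ h(t)=\tau^{-1}\theta^{-1}\Big(\frac{t-a_0}{b_0-a_0}\Big),\qquad h(c)=z_0, \]
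and $\tau h$ avoids the supports of $\chi_\pm$. By the Schwarz--Pick lemma, $h(\D(c,\rho))$ lies within hyperbolic distance $\log5$ of $z_0$. So on $\D(c,\rho)$ we have
\[ |Fh(t)-t|\le\beta+20\beta|t-a_0|\le\beta(1+60\rho+20L)\le\rho/20 \]
by the choice of $\beta$. This proves the claim.

In both cases $|fh-\id|\le\rho/10$. By Lemma \ref{lem:rouche}, there is a branch of $f^{-1}$ on $\D(f(z_0),\delta/7)$ taking $f(z_0)$ to $z_0$. If $\dist(w,\Sigma')\ge2\delta$, this applies to every $z_0\in f^{-1}(\D(w,\delta/14))$, and so $w\notin S(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
There is a homeomorphism of the plane taking each $V_n$ to $\D(n,1/4)$ and its two marked points to $n\pm i/4$. For $0<s<1/4$, let $T_{n,s}$ be the tube corresponding to $\D(n,1/4)\cup\{|\re z-n|<s\}$. As $s\to0$, the harmonic measures of the two sides of $T_{n,s}$ converge on $V_n$ to those of the two arcs of $\partial V_n$, by the maximum principle. Hence suitably normalised conformal maps $\sigma_s\colon T_{n,s}\to V_n$, taking the two ends to the marked points, converge to the identity locally uniformly on $V_n$. Fix $s$ so that $b_n=A_n\sigma_s$ is within $\eps_n/2$ of $A_n$ on $K_n$, and put $T_n=T_{n,s}$. These tubes have disjoint closures and tend to infinity.

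Choose $\delta_n>0$ with $\sum_n\delta_n<1/32$ and $\sum_{l\ge n}\delta_l<\eps_n/2$. Let $f_0=0$, and obtain $f_n$ by applying Lemma \ref{lem:insert} to $T_n$, $f_{n-1}$, $\Sigma_n$, $b_n$, $K_n$ and $\delta_n$. This is possible because $|f_{n-1}|\le\sum_{l<n}\delta_l$ on $\overline{T_n}$. The $f_n$ converge locally uniformly to a function $f$ with the required approximation property. Enlarging $K_1$ and decreasing $\eps_1$ if necessary, we may assume that $f$ is non-constant. Lemma \ref{lem:limit} then gives the bound on $S(f)$.
\end{proof}

The identity map of a disc is a block, with $\Sigma$ the boundary circle. We will need to open two gaps in this circle while changing the map by much less than the size of the gaps. The proof is in Appendix \ref{app}.

\begin{lemma}\label{lem:gap}
Let $Y$ be a round disc and $Q\subset\partial Y$ a set of two points. For small $\gamma>0$ there are blocks $(Y,A_\gamma,\Sigma_\gamma)$ such that, as $\gamma\to0$:
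\begin{enumerate}[(i)]
\item $A_\gamma=\id+O(\gamma^2)$, uniformly outside any fixed neighbourhood of $Q$;
\item $\Sigma_\gamma$ lies within $o(\gamma)$ of $\partial Y$, and $\dist(\Sigma_\gamma,Q)\ge c\gamma$ for a constant $c>0$.
\end{enumerate}
\end{lemma}

\section{The construction of $f$}\label{sec:constr}
The construction depends on a small constant $\eta$, which is fixed first, and on a much smaller number $\gamma$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $\gamma\to0$. They may depend on $\eta$, but are always uniform in the level $j$.

\subsection{A M\"obius model}
Let $m(\zeta)=\zeta/(\zeta+1)$, which maps $\Pi$ onto $\D$. In the coordinate $w=m(\zeta)$, the translation $\zeta\mapsto\zeta-1$ becomes $P(w)=2-1/w$. The maps
\[ G_0=\id,\qquad G_1(w)=\eta\,\frac{w+\eta}{w-\eta},\qquad G_2(w)=\eta\,\frac{\eta-w}{\eta+w},\qquad G_3(w)=-\frac{\eta^2}{w} \]
form a Klein four-group. For $i=1,2,3$, let $B_i=G_iG_{i-1}$; this involution interchanges $G_{i-1}(y)$ and $G_i(y)$. With $Z(w)=\eta^2(w-2)$, we have
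\begin{equation}\label{eq:ZP}
G_3=ZP.
\end{equation}
Fix a Riemannian metric on the group of M\"obius maps, and write $\|N\|$ for the distance from $N$ to the identity.

\begin{lemma}\label{lem:klein}
If $N$ is a M\"obius map close to the identity, then $NB_3NB_2NB_1N=G_3\tilde N$ with $\|\tilde N\|\le K\|N\|^2$, where $K$ depends only on $\eta$.
\end{lemma}
\begin{proof}
We have $\tilde N=(G_3^{-1}NG_3)(G_2^{-1}NG_2)(G_1^{-1}NG_1)N$. The derivative of $N\mapsto\tilde N$ at the identity sends a holomorphic vector field $\xi$ on the sphere to $\sum_iG_i^*\xi$, which is invariant under the group. The group is conjugate to $\{\pm w,\pm1/w\}$, and this fixes no non-zero field $(a+bw+cw^2)\partial_w$. So the derivative vanishes.
\end{proof}

For $i=1,2,3$, consider the round discs
\[ Y_i=m\big(\{|\zeta+\tfrac12|>r_i\}\cup\{\infty\}\big),\qquad (r_1,r_2,r_3)=(0.6,\,0.7,\,0.8). \]
They satisfy $Y_3\Subset Y_2\Subset Y_1\subset\{1/11\le|w|\le11\}$. On $\{|w|\ge1/20\}$, the maps $G_1,G_2,G_3$ differ from the constants $\eta,-\eta,0$ by at most $K_0\eta^2$, and have derivative at most $K_0\eta^2$, where $K_0\ge14$ is an absolute constant. We fix $\eta\le1/(100K_0)$. Then the discs $G_i(\overline{Y_i})$ are disjoint and lie in $\D(0,3\eta/2)$. We also put
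\[ W=\D(3\eta,\eta),\qquad W'=\D(3\eta,\eta/2). \]

Next, define round discs
\[ O_0=m(\{\re\zeta>-\tfrac34\}),\qquad O_j=P(Y_3)=m\big(\{|\zeta+\tfrac32|>r_3\}\cup\{\infty\}\big)\quad(j\ge1). \]
The circle $\partial Y_i$ crosses $\partial O_j$ transversally, in a set $Q_{ij}$ of two points. In the $\zeta$-coordinate these points have real part at most $-3/4$, so $Q_{ij}\cap\overline\D=\emptyset$.

Let $(G_{i-1}(Y_i),A_{ij},\Sigma_{ij})$ be the block given by Lemma \ref{lem:gap}, with gaps at $G_{i-1}(Q_{ij})$. There is a constant $c>0$ such that $G_{i-1}(\Sigma_{ij})$ lies within $o(\gamma)$ of
\[ \Gamma_{ij}=\{w\in\partial Y_i:\dist(w,\partial O_j)\ge c\gamma\}. \]
This set consists of an arc $\Gamma^\inn_{ij}$ inside $O_j$ and an arc $\Gamma^\out_{ij}$ outside $O_j$. None of these objects depends on $j$ for $j\ge1$.

\subsection{The blocks}
For $j\ge0$ we use two charts:
\[ \Lambda_j=\Lambda_0Z^j,\quad\text{where }\Lambda_0(w)=-\frac12+\frac w{1000},\qquad\text{and}\qquad\pi_j(w)=\exp(j+m^{-1}(w)). \]
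Since $Z(\D(0,12))\subset\D(0,14\eta^2)$, the discs $\Lambda_j(\D(0,12))$ are nested and shrink to a point $v$. There are three kinds of blocks.

\textit{The exponential block} has domain $\Lambda_0(O_0)$, map $\pi_0\Lambda_0^{-1}$, and $\Sigma=\{|z|=e^{-3/4}\}$. One of its marked points is $\Lambda_0(1)$.

\textit{The correctors} have domain $\pi_jG_i(Y_i)$, map $\Lambda_jA_{ij}B_i\pi_j^{-1}$, and $\Sigma=\Lambda_j(\Sigma_{ij})$, for $i=1,2,3$ and $j\ge0$.

\textit{The traps} have domain $\chi(\Nb(\Gamma,3\kappa\gamma))$, where $\kappa\in(0,c/4)$ is a small constant and $(\chi,\Gamma)$ runs through the following list, with $i=1,2,3$:
\[ \begin{array}{ll}
\text{level }-1:&(\id,\overline\D(0,e^{-3/4})),\quad(\Lambda_0,\Gamma^\out_{i0});\\[3pt]
\text{level }j\ge0:&(\pi_j,\overline W),\quad(\pi_j,\Gamma^\inn_{ij}),\quad(\pi_jZ,\Gamma^\out_{i,j+1}).
\end{array} \]
The \textit{core} of a trap is the closure of $\chi(\Nb(\Gamma,2\kappa\gamma))$. The map of a trap of level $l$ is affine, with image compactly contained in $\Lambda_{\nu(l)}(W')$, and $\Sigma$ is the boundary of the image. We choose these images to have pairwise disjoint closures. Here
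\[ \nu(l)=l+1\quad\text{for Theorem \ref{thm:A}},\qquad\nu(l)=\max(l,0)\quad\text{for Theorem \ref{thm:B}}. \]
This is the only difference between the two constructions.

\begin{lemma}
One can choose $\kappa$, independently of $\gamma$, so that for small $\gamma$ the domains of all the blocks are Jordan domains with pairwise disjoint closures.
\end{lemma}
\begin{proof}
The domains defined using $\Lambda_0$ lie in $\D(-1/2,0.012)$. This disc is disjoint from $\overline\D(0,0.48)$, which contains the first trap, and from the sector $|\arg z|<1$, which contains all the other domains. Within it, the arcs $\Gamma^\out_{i0}$ have distance at least $c\gamma$ from $O_0$.

In the sector, use the coordinate $\log z$. The correctors, and the traps built on $\overline W$ and on outer arcs, lie within $5\eta$ of the integers. They are separated from one another, because $Z(\Gamma^\out_{i,j+1})$ lies in $\D(0,14\eta^2)$ and has distance at least $c\eta^2\gamma$ from $Z(O_{j+1})=G_3(Y_3)$. The inner arcs of level $j$ lie on the circles of radius $r_i$ about $j-1/2$, which have distance at least $0.1$ from the integers. For $j\ge1$, these arcs keep a distance of order $\gamma$ from the closed disc of radius $r_3$ about $j-3/2$, which contains the inner arcs of level $j-1$. For $j=0$, they keep such a distance from the half-plane $\{\re\log z\le-3/4\}$. All remaining distances between these sets are bounded below independently of $\gamma$.
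\end{proof}

Let $f$ be given by Theorem \ref{thm:approx} for these blocks. Choosing the compact sets large enough and the errors small enough, we ensure the following.
\begin{enumerate}[(F1)]
\item $|\Lambda_j^{-1}f\pi_j-A_{ij}B_i|\le\gamma^2$ on $G_i(\{y\in Y_i:\dist(y,\partial Y_i)\ge\gamma^2\})$.
\item The equation $f\Lambda_0h(\zeta)=e^\zeta$ has a holomorphic solution with $|h-m|\le\gamma^{10}$ on the set $\{\re\zeta>-1/2,\ |\zeta|<2/\gamma\}$, and on each of the sets $m^{-1}(\Nb(\Gamma^\inn_{i0},2\kappa\gamma))$.
\item $S(f)\subset S_*\cup\{v\}\cup\bigcup_{i,j}(S^\inn_{ij}\cup S^\out_{ij})\cup\bigcup_TS_T$. Here $S_*=\overline\D(0,e^{-3/4}+\gamma^2)$; the sets $G_{i-1}\Lambda_j^{-1}(S^\inn_{ij})$ and $G_{i-1}\Lambda_j^{-1}(S^\out_{ij})$ lie within $o(\gamma)$ of $\Gamma^\inn_{ij}$ and $\Gamma^\out_{ij}$ respectively; and $T$ runs through the cores, with $S_T$ a thin neighbourhood of the set $\Sigma$ of the corresponding trap.
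\item $f$ is injective on each core $T$. The sets $f(T)$ and $S_T$, taken over all cores, are pairwise disjoint. If $T$ has level $l$, both lie in $\Lambda_{\nu(l)}(W')$.
\end{enumerate}
The function $f$ is non-constant and bounded on a sequence tending to infinity, so it is transcendental. By (F3), $f\in\B$.

\section{Perturbing $f$}\label{sec:pert}
Throughout this section, $g=\psi f\varphi^{-1}$ is entire, and $\psi$ and $\varphi$ are $\eps_1$-small. The number $\eps_1>0$ is chosen last, after $\gamma$ and $f$. All estimates are uniform in $g$.

\subsection{Moving the charts}
Let $\hL_j$ be the affine map which agrees with $\psi\Lambda_j$ at $0$ and $1$. By compactness of normalised quasiconformal maps, as $\eps_1\to0$ the maps
\[ \hL_j^{-1}\psi\Lambda_j\qquad\text{and}\qquad z\mapsto\varphi(e^jz)/\varphi(e^j) \]
converge to the identity locally uniformly, and \emph{uniformly in $j$}. Choose logarithms $b_j$ of $\varphi(e^j)$ so that $b_0$ is close to $0$ and $t_j=b_{j+1}-b_j$ is close to $1$. Put
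\[ \hp_j(w)=\exp(b_j+m^{-1}(w)),\quad Z_j=\hL_j^{-1}\hL_{j+1},\quad\rho_j=|e^{b_j-1/2}|,\quad\Delta_j=\overline\D(0,\rho_j). \]
We take $\eps_1$ so small that $|t_j-1|\le\gamma^3$, and that $Z_j$, $\hL_j^{-1}\psi\Lambda_j$ and $\hp_j^{-1}\varphi\pi_j$ are within $\gamma^3$ of $Z$, $\id$ and $\id$, respectively, on the bounded sets where these charts were used in Section \ref{sec:constr}.

For a core $T$, write $\hat T=\varphi(T)$. We call this a \textit{perturbed core}, and denote by $\hat W_j$ the one coming from $(\pi_j,\overline W)$. The perturbed core coming from $(\chi,\Gamma)$ contains $\hat\chi(\Nb(\Gamma,\kappa\gamma))$, where $\hat\chi$ is obtained from $\chi$ by replacing $\Lambda_0,\pi_j,Z$ with $\hL_0,\hp_j,Z_j$. We have $\hat W_j\cap\Delta_j=\emptyset$. If $T$ has level $l$, then
\begin{equation}\label{eq:core}
\hat T\subset\Delta_{l+1},\qquad g(\hat T)=\psi f(T)\subset\psi\Lambda_{\nu(l)}(W').
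\end{equation}

Let $F_j=\hL_j^{-1}g\hp_j$. Fix $d>0$ such that $Q_{ij}$ has distance greater than $3d$ from $\overline\D$, and also from $\overline{Y_{i+1}}$ if $i\le2$. By (F1) and Lemma \ref{lem:gap},
\begin{equation}\label{eq:F}
F_j=B_i+O(\gamma^2)\quad\text{on }G_i(\{y\in Y_i:\dist(y,\partial Y_i)\ge2\gamma^2,\ \dist(y,Q_{ij})\ge d\}).
\end{equation}
Hence $F_j$ has inverse branches $I_{ij}$ satisfying
\begin{equation}\label{eq:I}
I_{ij}=B_i+O(\gamma^2)\quad\text{on }G_{i-1}(\{y\in Y_i:\dist(y,\partial Y_i)>\gamma^{3/2},\ \dist(y,Q_{ij})>2d\}).
\end{equation}
The constants in \eqref{eq:F} and \eqref{eq:I} depend only on $\eta$.

\subsection{The inductive statement}
Write $x=\re\zeta$, and define
\[ \Omega=\{x>-\tfrac14,\ |\im\zeta|<2+x\},\quad\Omega_r=\Omega\cap\{x<r\},\quad M=1/\gamma,\quad\omega(x)=\max(1,e^{(x-2)/2}). \]
Let $k_0=1$ and $k_{j+1}=4k_j+3$.

\begin{prop}\label{prop:main}
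There are constants $C_1,C_2$, depending only on $\eta$, such that the following holds if $\gamma$, and then $\eps_1$, is small enough. For each $j\ge0$ there is a univalent map $H_j\colon\Pi\to\C$ with these properties, where $E_j=H_jm^{-1}$.
\begin{enumerate}[(a)]
\item $g^{k_j}\hL_jH_j(\zeta)=\exp(b_j+\zeta)$, and $g^{k_j-1}\hL_jH_j$ is injective on $\Pi$.
\item The M\"obius map $N_j$ with the same $2$-jet at $0$ as $E_j$ satisfies $\|N_j\|\le C_1\gamma^2$.
\item $|\Sw H_j(\zeta)|\le\gamma^2\big(2+C_2(1+x)^{-3}\big)$ on $\Omega$.
\item $|g^n\hL_jH_j(\zeta)|\le\rho_j\,\omega(x)$ for $\zeta\in\Omega$ and $0\le n<k_j$.
\item On each set $\Nb(\Gamma^\inn_{ij},\kappa\gamma)$ there is a holomorphic map $E_j^*$ such that $|E_j^*-\id|\le\gamma^{3/2}$, $g^{k_j}\hL_jE_j^*=\hp_j$, and $|g^n\hL_jE_j^*|\le\rho_j$ for $0\le n<k_j$.
\end{enumerate}
\end{prop}

We will choose $C_2$, then $C_1$, and then $\gamma$. From now on, implied constants may depend on $C_1$ and $C_2$ unless we say otherwise. We first draw two consequences of these properties. The first is an estimate for a linear differential equation, proved in Appendix \ref{app}.

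\begin{lemma}\label{lem:ode}
If (b) and (c) hold and $\gamma$ is small, then on $\Omega_{M+2}$ we have
\[ |N_j^{-1}H_j(\zeta)-m(\zeta)|\le K\gamma^2(1+|\zeta|),\qquad|H_j'(\zeta)|\le5\,|1+\zeta|^{-2}, \]
where $K$ depends only on $C_2$. In particular, $H_j=m+O(\gamma)$ on $\Omega_{M+2}$, and $H_j=m+O(\gamma^2)$ on $\Omega_4$.
\end{lemma}

The second says that the singular values fall into the traps.

\begin{lemma}\label{lem:land}
Suppose that (a)--(e) hold for all indices up to $j$, and let $0\le l\le j$.
\begin{enumerate}[(i)]
\item $g^{k_l}$ maps $\psi\Lambda_l(W')$ injectively into $\hat W_l$, and the earlier iterates of this set lie in $\Delta_l$.
\item Each of $\psi(S^\inn_{il})$, $\psi(S^\out_{il})$ and $\psi(S^\out_{1,j+1})$ is mapped injectively, by some $g^n$ with $n\ge0$, into the perturbed core built on the arc with the same indices. Until then, its iterates lie in $\Delta_{j+1}$.
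\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:ode}, $E_l=\id+O(\gamma^2)$ on $\D(0,6\eta)$. So by (a) and (d),
\begin{equation}\label{eq:link}
g^{k_l}\hL_l=\hp_lE_l^{-1}\quad\text{on }\D(0,5\eta),\qquad E_l^{-1}=\id+O(\gamma^2),
\end{equation}
and the earlier iterates lie in $\Delta_l$. This gives (i).

For (ii), consider first the points $w$ within $o(\gamma)$ of one of the arcs. If the arc is $\Gamma^\inn_{il}$, these points lie in the image of $E^*_l$, and (e) shows that $g^{k_l}\hL_l$ maps them injectively into the required perturbed core. If it is $\Gamma^\out_{i0}$, then $\hL_0(w)$ is already in the perturbed core. If it is $\Gamma^\out_{i,l+1}$, then $\hL_{l+1}(w)=\hL_l(Z_jw)$, and \eqref{eq:link} gives the same conclusion for $g^{k_l}\hL_{l+1}$. By (F3), this settles the sets with $i=1$.

Now let $i\in\{2,3\}$ and $1\le p<i$. By \eqref{eq:F} and \eqref{eq:link},
\[ \hL_l^{-1}g^{k_l+1}\hL_l=F_lE_l^{-1}=B_p+O(\gamma^2) \]
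on a fixed neighbourhood of $G_p(\overline{Y_i})$. This map is injective on a smaller neighbourhood, and takes $G_p(y)$ to $G_{p-1}(y)+O(\gamma^2)$. Applying it for $p=i-1,\dots,1$ brings the sets in question, in the chart $\hL_l$, within $o(\gamma)$ of the arcs $\Gamma^\inn_{il}$ and $\Gamma^\out_{il}$. This is the case already treated. All points visited lie in $\Delta_l$, in $\hp_l(\D(0,6\eta))$, or in a perturbed core of level at most $j$, and hence in $\Delta_{j+1}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
\textit{Step 1: it suffices to check (c) and (d) on $\Omega_M$.} Suppose that $H_j$ is univalent on $\Pi$ and satisfies (a). For $x\ge M$, property (c) follows from \eqref{eq:nehari}. For $n<k_j$, the map $y=g^n\hL_jH_j$ is univalent on $\Pi$ by (a). If (d) holds on $\Omega_M$, then $|y|\le\rho_j$ on $\D(0,1/4)$, so $|y'(0)|\le4\rho_j$. For $\zeta\in\Omega$ with $x\ge1$, the quantity $1-|m(\zeta)|^2=(1+2x)/|1+\zeta|^2$ is comparable to $1/x$. The growth theorem therefore gives $|y(\zeta)|\le K\rho_jx^2$, with $K$ absolute. For small $\gamma$ and $x\ge M$, this is at most $\rho_j\omega(x)$.

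\medskip
\textit{Step 2: the case $j=0$.} As $\eps_1\to0$, the maps $\psi$ and $\varphi$ tend to the identity locally uniformly. So by (F2), for small $\eps_1$ the equation $g\hL_0H_0(\zeta)=\exp(b_0+\zeta)$ has a solution within $2\gamma^{10}$ of $m$ on $\Nb(\Omega_M,1/8)$, and likewise near the inner arcs. Since $|m'|$ is at least a constant times $\gamma^2$ on these sets, Cauchy's estimates give (b), and give (c) on $\Omega_M$. Property (e), and (d) on $\Omega_M$, hold because $\hL_0(\D(0,12))\subset\Delta_0$. Finally $S(g)\subset\Delta_0$, so $g$ is a universal covering over $\C\setminus\Delta_0$ on each preimage component. As $\zeta\mapsto\exp(b_0+\zeta)$ is a universal covering $\Pi\to\C\setminus\Delta_0$, the map $H_0$ extends univalently to $\Pi$.

\medskip
Assume from now on that (a)--(e) hold for all indices up to $j$.

\medskip
\textit{Step 3: definition of $H_{j+1}$ on $\Omega_M$.} By \eqref{eq:I} and Lemma \ref{lem:ode}, the composition
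\[ \Psi=E_jI_{3j}\,E_jI_{2j}\,E_jI_{1j} \]
is defined on
\[ Y^*=\{y\in Y_3:\dist(y,\partial Y_3)>2\gamma^{3/2},\ |y|<1+d/2\}. \]
Indeed, the partial composition ending with $I_{ij}$, or with $E_jI_{ij}$, equals $G_i+O(\gamma^2)$ and takes values in $\D(0,2\eta)$. In particular $\Psi=G_3+O(\gamma^2)$. By (a), $g^{k_j+1}\hL_jE_jI_{ij}=\hL_j$. Thus, with $n_j=3(k_j+1)$,
\begin{equation}\label{eq:Psi}
g^{n_j}\hL_j\Psi=\hL_j,\qquad g^n\hL_j\Psi(Y^*)\subset\Delta_j\cup\hp_j(\D(0,2\eta))\subset\Delta_{j+1}\quad(0\le n<n_j).
\end{equation}

If $\zeta\in\Omega_M$, then $\zeta+t_j\in\Omega_{M+2}$ has real part greater than $2/3$. By Lemma \ref{lem:ode}, $H_j(\zeta+t_j)$ lies within $O(\gamma)$ of the closed disc $Y_*$ with diameter $[2/5,1]$. This disc lies in $Y_3\cap\overline\D$, so a fixed neighbourhood of it lies in $Y^*$. We may therefore define
\begin{equation}\label{eq:rec}
H_{j+1}(\zeta)=Z_j^{-1}\Psi H_j(\zeta+t_j),\qquad\zeta\in\Omega_M.
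\end{equation}
By \eqref{eq:ZP}, $H_{j+1}=m+O(\gamma^2)$ on $\Omega_2$. By \eqref{eq:Psi},
\begin{equation}\label{eq:shift}
g^{n_j}\hL_{j+1}H_{j+1}(\zeta)=\hL_jH_j(\zeta+t_j).
\end{equation}
Since $k_{j+1}=n_j+k_j$, this gives the equation in (a) on $\Omega_M$. Property (d) holds on $\Omega_M$ by \eqref{eq:Psi} for $n<n_j$. For $n\ge n_j$ it follows from \eqref{eq:shift}, because
\[ \rho_j\,\omega(x+\re t_j)\le\rho_je^{\re t_j/2}\omega(x)\le\rho_{j+1}\omega(x). \]

The same formula gives (e). A point $\zeta'\in m^{-1}(\Gamma^\inn_{i,j+1})+1$ satisfies $|\zeta'-\frac12|=r_i$ and $|\zeta'+\frac12|>r_3$, and hence $0\le\re\zeta'\le1.3$ and $|\im\zeta'|\le0.8$. So, for $w\in\Nb(\Gamma^\inn_{i,j+1},\kappa\gamma)$, the point $m^{-1}(w)+t_j$ lies in $\Omega_2$. Its image under $H_j$ is $P^{-1}(w)+O(\gamma^2)$. This lies in $Y^*$, because $w\in O_{j+1}=P(Y_3)$ has distance at least $c\gamma/2$ from $\partial O_{j+1}$. The map
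\[ E^*_{j+1}(w)=Z_j^{-1}\Psi H_j(m^{-1}(w)+t_j)=w+O(\gamma^2) \]
has the required properties, by \eqref{eq:Psi} together with (a) and (d) for the index $j$.

\medskip
\textit{Step 4: no singular orbit runs ahead.} We claim that
\begin{equation}\label{eq:post}
g^n(S(g))\subset\Delta_{j+1}\qquad\text{for }0\le n<k_{j+1}.
\end{equation}
Call a point \textit{slow} if its iterates of order less than $k_{j+1}$ lie in $\Delta_{j+1}$. A point of $\Delta_{j+1}$ whose image is slow is itself slow.

The set $\psi\Lambda_{j+1}(\D(0,4\eta))$ lies in $\hL_{j+1}H_{j+1}(\Omega_2)$, so its points are slow by Step 3. Points of perturbed cores of level at most $j$ are slow too. Indeed, by \eqref{eq:core} and Lemma \ref{lem:land}(i), the orbit of such a point remains in $\Delta_{j+1}$ either forever, or until it reaches $\psi\Lambda_{j+1}(W')$, which consists of slow points.

Now go through the $\psi$-images of the sets in (F3). The set $\psi(S_*)$ lies in a perturbed core of level $-1$. The sets listed in Lemma \ref{lem:land}(ii), and the sets $\psi(S_T)\subset\psi\Lambda_l(W')$ with $l\le j$, reach perturbed cores of level at most $j$ without leaving $\Delta_{j+1}$. The set $\psi(S^\inn_{1,j+1})$ lies in the image of $\hL_{j+1}E^*_{j+1}$, so it is slow by (e). All the remaining sets, and the point $\psi(v)$, lie in $\psi\Lambda_{j+1}(\D(0,4\eta))$. This proves \eqref{eq:post}.

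Consequently $g^{k_{j+1}}$ is a covering over $\C\setminus\Delta_{j+1}$, which is the image of $\Pi$ under $\zeta\mapsto\exp(b_{j+1}+\zeta)$. By the monodromy theorem, $H_{j+1}$ extends holomorphically to $\Pi$, and \eqref{eq:shift} continues to hold. It shows that $g^{k_{j+1}-1}\hL_{j+1}H_{j+1}$ is injective, and hence so is $H_{j+1}$. This proves (a), and (d) follows from Step 1.

\medskip
\textit{Step 5: the Schwarzian derivative.} We apply the chain rule to $\Psi$ near $Y_*$. By \eqref{eq:I} and Cauchy's estimates, the three factors $I_{ij}$ contribute $O(\gamma^2)$, with a constant depending only on $\eta$. By (c), $|\Sw E_j|\le2\gamma^2(2+C_2)$ on $\D(0,2\eta)$. Each of the three factors $E_j$ is applied after a map whose derivative is at most $2K_0\eta^2$, so together they contribute at most $24K_0^2\eta^4(2+C_2)\gamma^2$. By our choice of $\eta$,
\[ |\Sw\Psi|\le\gamma^2(K_1+C_2/25)\quad\text{near }Y_*, \]
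where $K_1$ depends only on $\eta$. \emph{We set $C_2=25K_1$.}

Let $\zeta\in\Omega_M$ and $x'=x+\re t_j\ge x+2/3$. By \eqref{eq:rec} and Lemma \ref{lem:ode},
\begin{align*}
|\Sw H_{j+1}(\zeta)|&\le|\Sw H_j(\zeta+t_j)|+\gamma^2(K_1+C_2/25)\cdot25\,(1+x')^{-4}\\
&\le\gamma^2\big(2+C_2(1+x')^{-3}+2C_2(1+x')^{-4}\big)\le\gamma^2\big(2+C_2(1+x)^{-3}\big).
\end{align*}
The last inequality holds because $(1+x)^{-3}-(1+x')^{-3}\ge3(x'-x)(1+x')^{-4}$. With Step 1, this proves (c).

\medskip
\textit{Step 6: the M\"obius part.} By Lemma \ref{lem:ode}, $E_j=N_j+O(\gamma^2)$ on $\D(0,2\eta)$ and near $P^{-1}(0)=1/2$, with a constant which does not depend on $C_1$. Substitute this and \eqref{eq:I} into \eqref{eq:rec}. On a fixed disc about $0$, we get
\[ E_{j+1}=Z^{-1}N_jB_3N_jB_2N_jB_1N_jP^{-1}+O(\gamma^2)=P\tilde N_jP^{-1}+O(\gamma^2), \]
again with a constant independent of $C_1$. Here we used \eqref{eq:ZP} and Lemma \ref{lem:klein}, which also gives $\|\tilde N_j\|\le KC_1^2\gamma^4$. By Cauchy's estimates,
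\[ \|N_{j+1}\|\le K_2(\gamma^2+C_1^2\gamma^4), \]
where $K_2$ depends only on $\eta$ and $C_2$. \emph{We set $C_1=2K_2$.} Then (b) holds as soon as $C_1\gamma\le1$.

None of the smallness conditions imposed on $\gamma$ and $\eps_1$ depends on $j$ or on $g$. The induction is complete.\qed

\section{Proofs of the main results}\label{sec:proofs}
Fix $\gamma$, $f$ and $\eps_1$ as in Proposition \ref{prop:main}.

\begin{lemma}\label{lem:free}
If $g=\psi f\varphi^{-1}$ is entire, with $\psi$ and $\varphi$ both $\eps_1$-small, then the points $g^n(\psi(s))$, where $n\ge0$ and $s\in S(f)$, are pairwise distinct. In the case of Theorem \ref{thm:A}, all these orbits are unbounded.
\end{lemma}
\begin{proof}
Let $X$ be the union of the perturbed cores. Define $R\colon X\to X$ as $g^{1+k_{\nu(l)}}$ on those of level $l$. By \eqref{eq:core} and Lemma \ref{lem:land}(i), $R$ maps them into $\hat W_{\nu(l)}$, and the intermediate iterates lie in $\Delta_{\nu(l)}$. By (F4), $R$ is injective.

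For $s\in S(f)\setminus\{v\}$, Lemma \ref{lem:land} provides a point $z_s\in X$ on the orbit of $\psi(s)$; if $s\in S_*$, we take $z_s=\psi(s)$. The sets $S_*$, $S^\inn_{ij}$ and $S^\out_{ij}$ land injectively in distinct perturbed cores, none of which is a $\hat W_l$. The sets $S_T\subset\Lambda_l(W')$ land in $\hat W_l$ under the injective map $g^{k_l}\psi$, and they are disjoint from the $f$-images of the cores. Hence $s\mapsto z_s$ is injective and $z_s\notin R(X)$. It follows that the points $R^p(z_s)$ are pairwise distinct. In particular, the orbit of $\psi(s)$ is infinite.

Suppose that the orbits of $\psi(s)$ and $\psi(s')$ meet, where $s,s'\ne v$. We show that $s=s'$.

In the case of Theorem \ref{thm:A}, for all large $l$, the first point of the orbit of $\psi(s)$ outside $\Delta_l$ exists, lies in $\hat W_l$, and has the form $R^p(z_s)$. The same holds for $s'$. For large $l$ these two points coincide, so $s=s'$.

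In the case of Theorem \ref{thm:B}, there is an $l$ such that the orbit of $\psi(s)$ eventually stays in $\Delta_{l+1}$ and leaves $\Delta_l$ infinitely often. From some time on, it does so only at points $R^p(z_s)$. The index $l$ is determined by any tail of the orbit, so it is the same for $s'$. Again $s=s'$.

Finally, by \eqref{eq:link}, for each $l$ the first point of the orbit of $\psi(v)$ outside $\Delta_l$ is $g^{k_l}(\psi(v))\in\hp_l(\D(0,\eta))$, which is not in $\hat W_l$. So this orbit is unbounded, and by the descriptions above it meets none of the others.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Let $g=\psi f\varphi^{-1}$ be entire, with $\psi$ and $\varphi$ both $(\eps_1/4)$-small. For $\lambda\in\D$, let $\psi_\lambda$ be the quasiconformal map with Beltrami coefficient $4\lambda\mu_\psi$ such that
\[ \psi_\lambda(0)=4\lambda\psi(0),\qquad\psi_\lambda(1)=1+4\lambda(\psi(1)-1). \]
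Define $\varphi_\lambda$ from $\varphi$ in the same way. Since $\mu_\varphi=f^*\mu_\psi$, each $g_\lambda=\psi_\lambda f\varphi_\lambda^{-1}$ is entire. By the Ahlfors--Bers theorem, this is a natural family, with $g_0=f$ and $g_{1/4}=g$. All the maps $\psi_\lambda$ and $\varphi_\lambda$ are $\eps_1$-small. By Lemma \ref{lem:free} and Proposition \ref{prop:conj}, $g$ is quasiconformally conjugate to $f$. So $f$ is structurally stable in $M_f$.

Now take $\psi=\varphi=\id$. In the case of Theorem \ref{thm:A}, the orbit of each point of $\hat W_0$ visits every $\hat W_l$, and returns to the bounded set $\Lambda_0(\D(0,12))$ after each visit. Since periodic points are dense in $J(f)$, the interior of $\hat W_0$ lies in a Fatou component $U$. In an eventually periodic Fatou component of an entire function, each orbit is either bounded or tends to infinity \cite{Ber93}. Hence $U$ is a wandering domain. All singular orbits are unbounded by Lemma \ref{lem:free}. As every attracting or parabolic cycle attracts a singular value, there are no such cycles.

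In the case of Theorem \ref{thm:B}, the iterate $f^{1+k_l}$ maps the closed Jordan domain $\hat W_l$ into its interior. So $\hat W_l$ contains an attracting periodic point for every $l\ge0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fam}]
Write $f_\lambda=\psi_\lambda f\varphi_\lambda^{-1}$. After composing with the inverses of $\psi_{\lambda_0}$ and $\varphi_{\lambda_0}$, we may assume that $\psi_{\lambda_0}=\varphi_{\lambda_0}=\id$. The Beltrami coefficients depend holomorphically on $\lambda$, so $\psi_\lambda$ and $\varphi_\lambda$ are $\eps_1$-small on a coordinate ball about $\lambda_0$. Apply Lemma \ref{lem:free} and Proposition \ref{prop:conj} to this ball.
\end{proof}

\appendix
\section{Proofs of Lemmas \ref{lem:gap} and \ref{lem:ode}}\label{app}
\begin{proof}[Proof of Lemma \ref{lem:gap}]
After an affine change of coordinates, $Y=\D$. Define
\[ A_\gamma(z)=\int_0^z\exp\Big(\gamma^2\sum_{q\in Q}\frac{qt}{(q-t)^2}\Big)\,dt. \]
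If $t=qe^{i\alpha}$, then $qt/(q-t)^2=-1/(4\sin^2(\alpha/2))$. So $|A_\gamma'|\le1$ on $\partial\D\setminus Q$, and the closure $\Sigma_\gamma$ of $A_\gamma(\partial\D\setminus Q)$ is compact.

Let $z\in\overline\D$ and $\delta=\dist(z,Q)\ge\gamma$. For $t\in[0,z]$ and $q\in Q$, we have $|q-t|\ge(\delta+|z-t|)/3$. Integrating along the radius gives
\begin{equation}\label{eq:gap}
|A_\gamma(z)-z|\le K\gamma^2/\delta
\end{equation}
with $K$ absolute. This proves (i).

For (ii), rotate so that $1\in Q$, and put $\Phi_\gamma(u)=(A_\gamma(e^{i\gamma u})-1)/(i\gamma)$ for real $u\ne0$. As $\gamma\to0$, the derivative $\Phi_\gamma'(u)$ converges boundedly to $e^{-1/u^2}$. By \eqref{eq:gap}, $|\Phi_\gamma(u)-u|\le K/|u|+o(1)$ for fixed $|u|\ge2$. Hence, uniformly on bounded subsets of $(0,\infty)$,
\[ \Phi_\gamma(u)\to u+\int_u^\infty(1-e^{-1/t^2})\,dt\ \ge\ \int_0^\infty(1-e^{-1/t^2})\,dt=\sqrt\pi. \]
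On $(-\infty,0)$ the limit is the odd extension of this function. So, for any fixed $U$, boundary points within $U\gamma$ of $Q$ are mapped within $o(\gamma)$ of the circle, and at distance at least $(\sqrt\pi-o(1))\gamma$ from $Q$. The other boundary points are moved by at most $K\gamma/U$. As $U$ is arbitrary, (ii) follows.

It remains to check the covering property of a block. Since $A_\gamma'\ne0$, it can fail only if $A_\gamma$ tends to some $w\in\C\setminus\Sigma_\gamma$ along a path tending to $\partial\D$. Such a path cannot accumulate on $\partial\D\setminus Q$, so it converges to some $q\in Q$. In the coordinate $s=\frac\gamma2\cdot\frac{q+z}{q-z}$, which ranges over the right half-plane, we have $dA_\gamma/ds=\beta(s)e^{s^2}$, where $\beta$ is holomorphic near $\infty$ with a double zero there. As for the error function, integration by parts gives
\[ A_\gamma=c_\pm+(1+o(1))\frac{\beta(s)e^{s^2}}{2s}\qquad(s\to\infty,\ \pm\im s\ge0), \]
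where $c_\pm\in\Sigma_\gamma$ are the limits along the imaginary axis. Since $w\ne c_\pm$, the modulus of the last term stays bounded above and below along the path. This forces $\arg s\to\pi/4$ or $\arg s\to-\pi/4$. For the corresponding sign, a continuous argument of $A_\gamma-c_\pm$ is then $\im s^2+O(1)$, which is unbounded. This contradicts convergence to $w$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ode}]
Let $u$ solve $u''+\frac12(\Sw H_j)u=0$ with $u(0)=u'(0)=1$. Then
\[ u(\zeta)=1+\zeta-\frac12\int_0^\zeta(\zeta-t)\,\Sw H_j(t)\,u(t)\,dt. \]
Put $p(\zeta)=u(\zeta)/(1+\zeta)$ and $r=|\zeta|$. The set $\Omega$ is convex. On it, $|1+\zeta|\ge\max(r,3/4)$, and $|1+\zeta|$ is comparable to $1+x$. By (c), we have $|p(\zeta)-1|\le\lambda(\zeta)\sup_{[0,\zeta]}|p|$, where
\[ \lambda(\zeta)=\frac{\gamma^2}{2|1+\zeta|}\int_0^\zeta|\zeta-t|\,|1+t|\Big(2+\frac{C_2}{(1+\re t)^3}\Big)|dt|\le\gamma^2\Big(\frac{r^2}6+\frac r2+K'C_2\Big) \]
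and $K'$ is absolute. On $\Omega_{M+2}$ we have $\gamma^2r^2\le2+o(1)$, so $\lambda\le0.35$ for small $\gamma$. Therefore $\sup|p|\le1/0.65$, and $|p-1|\le\lambda/0.65\le0.54$ on $\Omega_{M+2}$.

In particular, $u$ has no zeros there. The function $\tilde H(\zeta)=\int_0^\zeta u^{-2}$ has the same Schwarzian derivative as $H_j$, and the same $2$-jet at $0$ as $m$. So $\tilde H=N_j^{-1}H_j$. Since $m'=(1+\zeta)^{-2}$, we obtain
\[ |\tilde H'|\le4.8\,|1+\zeta|^{-2},\qquad|\tilde H'-m'|=\frac{|p^{-2}-1|}{|1+\zeta|^2}\le K\gamma^2, \]
with $K$ depending only on $C_2$. Integrating gives the first inequality of the lemma. It shows that $\tilde H(\Omega_{M+2})\subset\D(0,2)$. On this disc, $N_j=\id+O(\gamma^2)$ and $N_j'=1+O(\gamma^2)$ by (b). The remaining statements follow.
\end{proof}

\end{document}
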